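# A local relative trace formula for reductive $p$-adic pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish a local relative trace formula for a connected reductive $p$-adic group relative to two arbitrary connected reductive subgroups. There is no hypothesis of rank, symmetry or temperedness, so the truncated kernel may grow exponentially. The spectral side is a finite sum of integrals of iterated residues of regularized periods. The geometric side is the finite part of an integral of weighted orbital integrals, plus a term carried by the singular set. We also invert all convergent orbital integrals, regular or not. For symmetric subgroups, each of them is, on every Bernstein component, a finite sum of contour integrals of rational families of relative characters.

## 1 Introduction

Let $G$ be a connected reductive group over a finite extension $F$ of $\mathbb Q_p$, and let $H_1,H_2$ be any two connected reductive subgroups. This paper gives a local relative trace formula for $G$ relative to $L:=H_1\times H_2$, and an inversion formula for the orbital integrals of $L$ on $G$. Symmetric pairs of every type and rank are included.

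For $f=f_1\otimes f_2$ with $f_1,f_2\in C_c^\infty(G)$, we set
$$K_f(x,y):=\int_G f_1(x^{-1}gy)f_2(g)\,dg,\qquad K^n(f):=\int_{|x|\le n,\ |y|\le n}K_f(x,y)\,dx\,dy,$$
where $x\in H_1$, $y\in H_2$ and $|\cdot|$ measures the size of the Cartan component. The problem is to expand $K^n(f)$ over the orbits of $L$ and over the representations of $G$.

The model is the local trace formula of J. Arthur [Ar1], which leads to the Fourier transforms of weighted orbital integrals [Ar2]. B. Feigon [F] introduced regularized local periods and obtained a relative formula for $PGL(2)$. P. Delorme, P. Harinck and S. Souaifi [DHSo] found the geometric expansion for unramified Galois pairs with split fixed subgroup, with the inversion of orbital integrals as a stated aim. Delorme and Harinck [DH] then found the spectral expansion for $PGL(2)$ and inverted some orbital integrals. For the unitary Gan–Gross–Prasad pairs, where no truncation is needed, see R. Beuzart-Plessis [BP].

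In those cases the truncated kernel grows at most polynomially. This fails for $(GL(2m),Sp(2m))$, for $(SO(2m),SO(2m-1))$ and for many other pairs. Moreover, the spectrum of $L^2(G/H_2)$ no longer suffices to invert orbital integrals (cf. the Remark in section 9). We therefore work with exact identities throughout.

For large $n$, the sequence $K^n(f)$ is exactly an exponential polynomial (cf. Proposition 4.2). Let $\mathcal J^n(f)$ be its polynomial part. For a discrete series $\tau$ of a Levi subgroup, let $\mu_\tau$ be the Plancherel density, and let $Z_\tau(f)$ be the generating series, in a variable $t$, of the products of truncated periods. It is a rational function of $t$ and of the unramified twist of $\tau$, and its poles lie on an explicit arrangement of translated subtori (cf. Proposition 5.1). Our first main result (cf. Theorems 7.1 and 8.2) is the identity of polynomials in $n$
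$$\operatorname{pf}\!\int_{L\backslash G^{\rm reg}}WO^n_\gamma(f)\,d\gamma+\mathcal J^n_{\rm sing}(f)=\sum_\tau\sum_{\mathfrak f}m_{\mathfrak f}\int_{Y_{\mathfrak f}^+}\operatorname{Res}_{\mathfrak f}\big(t^{-n}\mu_\tau Z_\tau(f)\big),$$
both sides being equal to $\mathcal J^n(f)$. Here $\mathfrak f$ runs over the flags of the arrangement which end in $\{t=1\}$. The numbers $m_{\mathfrak f}\in\{0,\pm1\}$ are given by a geometric rule and do not depend on $f$. The term $\mathcal J_{\rm sing}^n(f)$ vanishes if $f_1$ or $f_2$ has regular support. When a stabilizer has anisotropic connected center, its weight is the inverse of its Euler–Poincaré density. For the two families of pairs named above (with $m\geq 3$), the whole formula is invariant.

Our second main result (cf. Theorem 9.1) inverts every convergent orbital integral $\nu$, for any algebraic subgroup of $G\times G$:
$$\nu(f)=\sum_{\mathfrak s}\sum_Y\int_{Y^+}\nu_{Y,\lambda}(f)\,d\lambda .$$
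Here $\mathfrak s$ is a Bernstein component and $Y$ is a translated torus of cuspidal data. The $\nu_{Y,\lambda}$ are invariant distributions depending rationally on $\lambda$. If $H_1$ and $H_2$ are symmetric, they are relative characters of representations of finite length. A. Aizenbud, D. Gourevitch and E. Sayag [AGS] proved that such characters are dense among invariant distributions; for orbital integrals we obtain an integral formula. The representations involved are not claimed to be irreducible or unitary. We express $\mathcal J^n_{\rm sing}$ as a residue but do not evaluate it further.

Several ideas are borrowed. The use of the polynomial part comes from [Ar1] and [JLR], and critical exponents appear as the obstruction to invariance in [JLR] and [Sa]. Lemma 6.2 is a version in several variables of ([DH] Lemma 6.1). Contours are moved as in Langlands' residue calculus (cf. [Ar3]), and the uniqueness in Lemma 6.3 is analogous to ([O] Lemma 3.4). The continuation in two variables in Lemma 8.1 follows ([DH] Proposition 5.1), where it is attributed to E. Lapid. The rationality of $p$-adic volumes is due to J. Denef [D].

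## 2 Notation

Let $\varpi$ be a uniformizer of $F$, $\operatorname{val}$ its valuation and $q$ the cardinality of its residue field. We use the same letter for an algebraic group over $F$ and for its $F$-points. The words connected and reductive refer to the algebraic group. Haar measures are fixed, and $\check f(g):=f(g^{-1})$.

An *exponential polynomial* on $\mathbb N^r$ is a finite sum of functions $P(n)c_1^{n_1}\cdots c_r^{n_r}$, with $P$ a polynomial and $c_j\in\mathbb C^*$. A sequence $(a_n)$ agrees with one for large $n$ if and only if $A(t)=\sum a_nt^n$ is rational. Its *polynomial part*, the term with $c_1=1$, is then
$$n\longmapsto-\operatorname{Res}_{t=1}\,t^{-n}A(t)\frac{dt}{t}.\tag{2.1}$$
If the sequence converges, this polynomial is constant and equal to the limit. We also note:

**(2.2)** If $B(t)=(1-t)A(t)$ has a pole of order at most $d$ at $1$, the polynomial part has degree at most $d$, and its coefficient of $n^d$ is $\lim_{t\to1}(1-t)^dB(t)/d!$.

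Let $S$ be a connected reductive group. We fix a maximal split torus $A_S$, with centralizer $M_S$. Let $K_S$ be the stabilizer of a special point in the apartment of $A_S$ in the extended building. For a cocharacter $e$ of $S$, we put $\varpi^e:=e(\varpi)$ and denote by $\rho_S(e)$ the sum of the positive weights of $e$ on the Lie algebra of $S$, with multiplicities.

The group $\Lambda_S:=M_S/(M_S\cap K_S)$ is a lattice in $\mathfrak a_S:=X_*(A_S)\otimes\mathbb R$. It contains $X_*(A_S)$ with finite index, through $e\mapsto\varpi^e$. We choose representatives $m_a$, $a\in\Lambda_S$, with $m_{a+e}=m_a\varpi^e$. Let $\Lambda_S^+$ be the set of dominant elements, on which $\rho_S$ extends to a linear form with integer values. Each $s\in S$ lies in $K_Sm_aK_S$ for a unique $a=a_S(s)\in\Lambda_S^+$. We use three standard facts.

**(2.3)** The number $q^{-\rho_S(a)}\operatorname{vol}(K_Sm_aK_S)$ depends only on the open face of the dominant chamber containing $a$ ([M] 3.2.15).

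**(2.4)** There are arbitrarily small open normal subgroups $J$ of $K_S$, called *good*, which have an Iwahori factorization for every parabolic subgroup containing $M_S$. They satisfy $\operatorname{vol}(Jm_aJ)=q^{\rho_S(a)}\operatorname{vol}(J)$ for $a\in\Lambda_S^+$, and $J\varpi^eJ\varpi^{e'}J=J\varpi^{e+e'}J$ for $e,e'$ in the same closed chamber ([R] V.5).

**(2.5)** For a Weyl invariant Euclidean norm, $\|a_S(xsy)-a_S(s)\|_2\le\|a_S(x)\|_2+\|a_S(y)\|_2$ ([K] Lemma 2.3).

*Definable* refers to the semi-algebraic language of ([CGH] §3). It has constants from $F$, a sort for the ordered group $\mathbb Z$, the valuation and the angular components. Compact open subsets of affine varieties are definable. A *definable measure* is carried by a definable submanifold, and is given there by a constant multiple of a density whose value on tangent frames is $q^\alpha$, with $\alpha$ a definable integer valued function. Haar measures are definable. We need the following results ([D]; [CGH] Theorems 2.1.9 and 3.1.1).

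**(2.6)** Definable subsets of $\mathbb Z^k$ are Presburger sets. Given such a set and finitely many definable integer valued functions on it, it is a finite disjoint union of sets $b+\mathbb Ne_1+\dots+\mathbb Ne_r$, with linearly independent $e_j$, on which the functions are affine.

**(2.7)** If $(U_a)$ is a definable family of sets of finite measure for a definable measure $\nu$, the pieces can be chosen so that $a\mapsto\nu(U_a)$ is an exponential polynomial on each of them.

**2.1 Lemma.** *Let $J\subset S$ be good. Let $\Omega\subset S$ and $\alpha_1,\dots,\alpha_k:S\to\mathbb Z$ be definable and bi-invariant under $J$. Let $\nu$ be a definable Radon measure on $S$. Then $\Omega$ is a finite disjoint union of sets, called sectors,*
$$\bigsqcup_{n\in\mathbb N^r}Jx\varpi^{n\cdot e}yJ,\qquad n\cdot e:=n_1e_1+\dots+n_re_r,$$
*where $x,y\in S$ and the $e_j\in X_*(A_S)$ are dominant and linearly independent. On each sector the $\alpha_i$ are affine in $n$. The $n$-th double coset has Haar measure $c\,q^{\rho_S(n\cdot e)}$ for a constant $c$, and its $\nu$-measure is an exponential polynomial in $n$.*

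*Proof.* We choose representatives of $K_S/J$ and order their pairs $(k,k')$. The double coset $Jkm_ak'J$ depends on $m_a$ only modulo $A_S\cap J$. A class modulo this open subgroup is described by valuations and angular components. Hence the condition $s\in Jkm_ak'J$ is definable in $(s,a)$. In particular $a_S$ is definable.

For each pair, consider the definable set of $a\in\Lambda_S^+$ such that $Jkm_ak'J$ lies in $\Omega$ and is not obtained from an earlier pair. We apply (2.6) and (2.7) to this set, and subdivide the pieces so that the $e_j$ lie in $X_*(A_S)$. They are dominant because the pieces lie in $\Lambda_S^+$. We take $x=km_b$ and $y=k'$. The Haar measure is given by (2.4). ∎

## 3 Induced representations and Plancherel formula

A *monomial* on a complex torus is a nonzero multiple of a character. A *coset* is a translate of a subtorus; it is connected.

Let $P$ be a standard parabolic subgroup of $G$ with Levi subgroup $M$. Let $X(M)$ be the torus of unramified characters of $M$, and $X(M)_u$ its maximal compact subgroup. For a unitary discrete series $\tau$ of $M$, we realize the representations $\pi_\chi:=i_P^G(\tau\otimes\chi)$ on one space $V_\tau$ of functions on $K_G$. Their matrix coefficients are then regular functions of $\chi$. For $J$ good, $\operatorname{pr}_J$ denotes the projector onto $V_\tau^J$.

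Harish-Chandra's Plancherel formula ([W] VIII.1) reads
$$f(1)=\sum_\tau\int_{X(M)_u}\operatorname{tr}\pi_\chi(f)\,\mu_\tau(\chi)\,d\chi,\qquad f\in C_c^\infty(G).\tag{3.1}$$
The sum is over the pairs $(M,\tau)$ modulo conjugation and twisting, and only finitely many satisfy $V_\tau^J\ne0$. The measure $d\chi$ has mass one, all constants being included in $\mu_\tau$. By ([W] Lemme V.2.1), $\mu_\tau$ is regular on $X(M)_u$ and is a product of rational functions, each of which depends on one character of $X(M)$. So its polar divisor is a union of cosets which avoid $X(M)_u$.

For $e\in X_*(A_G)$, let $U_e$ be the unipotent subgroup contracted by $\varpi^e$. By the geometric lemma ([R] VI.5), there is a finite set $\mathcal E(\tau,e)$ of monomials whose values at $\chi$ include all eigenvalues of $\varpi^e$ on the unnormalized Jacquet module $(\pi_\chi)_{U_e}$. They have the form $c\,\chi(\varpi^{we})$, where $w$ is in the Weyl group and $c$ comes from an exponent of $\tau$ and a modulus character.

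Below, a power series in $t$ with coefficients regular in $\chi$ is said to be rational with denominator $Q$ if its product with $Q$ is a polynomial in $t$.

**3.1 Lemma.** *Let $e_1,\dots,e_r\in X_*(A_G)$ lie in one closed chamber, let $k_1,\dots,k_r$ be positive integers, and let $\psi(n)=P(n)c_1^{n_1}\cdots c_r^{n_r}$ with $P$ a polynomial. Then*
$$\sum_{n\in\mathbb N^r}\psi(n)\,t^{n\cdot k}\operatorname{pr}_J\pi_\chi(\varpi^{n\cdot e})\operatorname{pr}_J$$
*is rational, with denominator a product of factors $1-c_jt^{k_j}\beta(\chi)$, $\beta\in\mathcal E(\tau,e_j)$.*

*Proof.* Let $A_j(\chi)$ be the endomorphism $\operatorname{pr}_J\pi_\chi(\varpi^{e_j})$ of $V_\tau^J$. By (2.4), the operator in the sum is $\prod_jA_j(\chi)^{n_j}$. So the series is rational, and its denominator is a product of powers of the $\det(1-c_jt^{k_j}A_j(\chi))$.

The map $V_\tau^J\to(\pi_\chi)_{U_{e_j}}$ intertwines $A_j(\chi)$ with $\varpi^{e_j}$, and $A_j(\chi)$ is nilpotent on its kernel ([R] VI.6). Hence every nonzero eigenvalue is some $\beta(\chi)$. There are finitely many possible lists of multiplicities, so one list is valid on a Zariski dense subset of $X(M)$. The corresponding factorization of the determinant then holds everywhere. ∎

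We recall the Bernstein center [BD]. Each component $\mathfrak s$ is given by a cuspidal pair $(M_{\mathfrak s},\sigma)$. We put $T_{\mathfrak s}:=X(M_{\mathfrak s})$. The center $\mathfrak Z_{\mathfrak s}$ of the component is the ring of invariants in $\mathbb C[T_{\mathfrak s}]$ of a finite group $W_{\mathfrak s}$, whose elements are composites of an automorphism and a translation. It acts on $C_c^\infty(G)$ and commutes with $G\times G$. Each $f$ is the finite sum of the $1_{\mathfrak s}f$, where $1_{\mathfrak s}$ is the unit of $\mathfrak Z_{\mathfrak s}$.

We write $\varphi^\natural$ for the average of $\varphi\in\mathbb C[T_{\mathfrak s}]$ over $W_{\mathfrak s}$, and $\mathfrak m_\lambda\subset\mathfrak Z_{\mathfrak s}$ for the maximal ideal of $\lambda\in T_{\mathfrak s}$. An unramified character is determined by its restriction to a minimal Levi subgroup. This gives:

**(3.2)** If the $\pi_\chi$ belong to $\mathfrak s$, then $z\in\mathfrak Z_{\mathfrak s}$ acts on $\pi_\chi$ by $z(j_\tau(\chi))$, where $j_\tau:X(M)\to T_{\mathfrak s}$ is a translate of an injective homomorphism. Otherwise $z$ acts by $0$.

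## 4 The truncated kernel

The group $L=H_1\times H_2$ acts on $G$ by $(x,y)\cdot g=xgy^{-1}$. Conjugating the $H_i$ amounts to translating $f_1$ and $f_2$, so we may assume that $A_{H_i}\subset A_G$.

On each $\mathfrak a_{H_i}$ we fix a norm $\|\cdot\|$, defined as the maximum of the absolute values of a finite Weyl stable spanning set of linear forms integral on $\Lambda_{H_i}$. We put $|h|:=\|a_{H_i}(h)\|$ and $|(x,y)|:=\max(|x|,|y|)$. This function on $L$ is proper, definable, bi-invariant under $K_L$ and invariant under inversion. The maximum of the two norms defines $\|e\|$ for every cocharacter $e$ of $L$, by conjugation into $A_L$. By (2.5):

**(4.1)** For fixed $l,l'\in L$, the difference $|l\varpi^el'|-\|e\|$ is bounded as $e$ runs over the cocharacters of a fixed split torus of $L$.

The truncated kernel and the truncated periods are
$$K^n(f)=\int_{|l|\le n}K_f(l)\,dl,\qquad P^n_{i,\chi}:=\int_{h\in H_i,\ |h|\le n}\pi_\chi(h)\,dh.$$

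**4.1 Lemma.** *Put $K^n_\chi(f):=\operatorname{tr}\big(P^n_{1,\chi}\,\pi_\chi(f_1)\,P^n_{2,\chi}\,\pi_\chi(\check f_2)\big)$. Then*
$$K^n(f)=\sum_\tau\int_{X(M)_u}K^n_\chi(f)\,\mu_\tau(\chi)\,d\chi,$$
*and the $\tau$ which contribute lie in a finite set independent of $n$.*

*Proof.* If $h(g)=f_1(x^{-1}gy)$, then $K_f(x,y)=(h*\check f_2)(1)$ and $\pi_\chi(h)=\pi_\chi(x)\pi_\chi(f_1)\pi_\chi(y^{-1})$. We apply (3.1) and integrate over a compact set, using $|y^{-1}|=|y|$. ∎

For a cocharacter $e=(e',e'')$ of $L$, we put
$$\varepsilon(e):=\rho_{H_1}(e')+\rho_{H_2}(e'')-\rho_G(e'').$$
We call $e$ *critical* if $e'$ and $e''$ are conjugate in $G$ and $\varepsilon(e)=0$. Let $d$ be the largest number of linearly independent elements of $X_*(A_L)$ all of whose combinations with coefficients in $\mathbb N$ are critical.

**4.2 Proposition.** *For large $n$, the sequence $K^n(f)$ is an exponential polynomial. Its polynomial part $\mathcal J^n(f)=\sum_k\mathcal J_k(f)n^k$ has degree at most $d$. The coefficient $\mathcal J_d(f_1\otimes f_2)$ is $L$-invariant in each of $f_1$ and $f_2$.*

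*Proof.* We may suppose that $f_i$ is the characteristic function of $g_iJ$, with $J$ good in $G$. Then $K_f(x,y)$ is the volume of $xg_1Jy^{-1}\cap g_2J$. This set is empty or is a left coset of $J\cap yJy^{-1}$. By (2.4),
$$K_f(x,y)=\operatorname{vol}(J)\,q^{-\rho_G(a_G(y))}\,\mathbf 1_\Omega(x,y),$$
where $\Omega\subset L$ is definable and bi-invariant under an open subgroup.

Fix $l_1,l_2\in L$. We apply Lemma 2.1 to $\Omega$ and to the three functions $|l|$, $|l_2ll_1^{-1}|$ and $\rho_G(a_G(y))$ of $l=(x,y)$. Let $e=(e',e'')$ be a combination, with coefficients in $\mathbb N$, of the generators $e_j$ of a sector. On $\Omega$, the difference $a_G(x)-a_G(y)$ is bounded by (2.5). Following the sector in the direction $e$, we deduce that $e'$ and $e''$ are conjugate in $G$. By (2.5) and (4.1), the slopes of the three affine functions in this direction are $\|e\|$, $\|e\|$ and $\rho_G(e'')$. In particular $\varepsilon$ is additive on these combinations, so at most $d$ of the $e_j$ satisfy $\varepsilon(e_j)=0$.

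The contribution of the sector to
$$(1-t)\sum_nK^n(f)t^n=\int_LK_f(l)\,t^{|l|}\,dl$$
has the form
$$c\,t^{n_0}\prod_j\big(1-q^{\varepsilon(e_j)}t^{\|e_j\|}\big)^{-1}.$$
This proves the first two assertions. Translating $f_1$ by $l_1$ and $f_2$ by $l_2$ replaces $t^{|l|}$ by $t^{|l_2ll_1^{-1}|}$ in the integral. On each sector this changes only $n_0$. The invariance of $\mathcal J_d$ follows from (2.2). ∎

Suppose $H_1=H_2=H$ and put $\delta:=2\rho_H-\rho_G$. For conjugate $e',e''$ we have $2\varepsilon(e)=\delta(e')+\delta(e'')$. The inequality $\delta\le0$ is the temperedness condition which Y. Benoist and T. Kobayashi [BK] found for real groups. For a Galois pair, $\delta=0$ and $d$ is the split rank of $H$.

For the split pairs $(GL(2m),Sp(2m))$, $(E_6,F_4)$ and $(SO(2m),SO(2m-1))$ with $m\ge3$, comparing the weights of $H$ on $\mathfrak h$ and on $\mathfrak g/\mathfrak h$ gives $\delta(e)>0$ for all $e\neq0$. For these pairs $K^n(f)$ can grow exponentially, but $d=0$, so $\mathcal J^n$ is independent of $n$ and invariant.

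## 5 Regularized periods

We subdivide the dominant chamber of $\mathfrak a_{H_i}$ into a rational simplicial fan. We require that each cone lie in a closed chamber of $G$ and that $\|\cdot\|$ be linear on it. On each ray of the two fans we choose a cocharacter, all of them of the same norm $N$. Let $\mathcal B_i(\tau)$ consist of $1$ and of the monomials
$$q^{\rho_{H_i}(e)}\beta,\qquad e\text{ a chosen cocharacter of }H_i,\quad\beta\in\mathcal E(\tau,e).$$

**5.1 Proposition.** *The series $Z_\tau(f)(t,\chi):=\sum_{n\ge0}K^n_\chi(f)t^n$ is rational. Its denominator is a product of factors*
$$1-t^Nb_1(\chi)b_2(\chi),\qquad b_i\in\mathcal B_i(\tau).$$

*Proof.* Let $f_1$ and $f_2$ be bi-invariant under a good subgroup $J$. In $K_\chi^n(f)$ we may replace $P^n_{i,\chi}$ by $\tilde P^n_{i,\chi}:=\operatorname{pr}_JP^n_{i,\chi}\operatorname{pr}_J$. Let $E_\chi$ be the average of $\pi_\chi$ over $K_{H_i}$. Then
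$$(1-t)\sum_n\tilde P^n_{i,\chi}t^n=\sum_{a\in\Lambda_{H_i}^+}\operatorname{vol}(K_{H_i}m_aK_{H_i})\,t^{\|a\|}\operatorname{pr}_JE_\chi\pi_\chi(m_a)E_\chi\operatorname{pr}_J .$$
The lattice points of a relatively open cone of the fan form a finite disjoint union of sets $a_0+\sum\mathbb Ne_j$, where the $e_j$ are chosen cocharacters. On such a set, (2.3) shows that the volume is a constant times $q^{\rho_{H_i}(n\cdot e)}$. The operator is
$$\big(\operatorname{pr}_JE_\chi\pi_\chi(m_{a_0})\big)\,\pi_\chi(\varpi^{n\cdot e})\,\big(E_\chi\operatorname{pr}_J\big).$$
The outer factors are regular in $\chi$. For a small good $J'$, we can insert $\operatorname{pr}_{J'}$ on both sides of the middle factor. By Lemma 3.1, $\sum_n\tilde P^n_{i,\chi}t^n$ is rational, with denominator a product of factors $1-t^Nb$, $b\in\mathcal B_i(\tau)$.

Hence there are integers $n_0$ and $m$, independent of $\chi$, with the following property. For $n\ge n_0$, each entry of $\tilde P_{i,\chi}^{n+Nk}$, as a function of $k\in\mathbb N$, is a linear combination of the $k^jb(\chi)^k$ with $j<m$ and $b\in\mathcal B_i(\tau)$. Therefore $K_\chi^{n+Nk}(f)$ is a linear combination of the $k^j(b_1b_2)(\chi)^k$ with $j<2m$. It follows that
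$$Z_\tau(f)\prod_{b_1,b_2}(1-t^Nb_1b_2)^{2m}$$
has no terms beyond a degree independent of $\chi$. ∎

For the inversion formula we need a variant. We define $|\cdot|$ on $G$ in the same way as on $H_i$.

**5.2 Proposition.** *Let $\nu$ be a definable Radon measure on $G$ and let $f\in C_c^\infty(G)$. The series*
$$Z^\nu_\tau(f)(t,\chi):=\sum_{n\ge0}t^n\int_{|g|\le n}\operatorname{tr}\big(\pi_\chi(g^{-1})\pi_\chi(f)\big)\,d\nu(g)$$
*is rational, with denominator a product of factors $1-t^kb(\chi)$, where $k>0$ and $b$ is a monomial.*

*Proof.* Let $f$ be bi-invariant under a good $J$. We apply Lemma 2.1 to $G$, to $|\cdot|$ and to the image of $\nu$ under inversion. On the $n$-th double coset of a sector, $\operatorname{tr}(\pi_\chi(g)\pi_\chi(f))$ is constant, with value
$$\operatorname{tr}\big(\pi_\chi(\varpi^{n\cdot e})\pi_\chi(y)\pi_\chi(f)\pi_\chi(x)\big).$$
The slopes $\|e_j\|$ of $|\cdot|$ are positive. So Lemma 3.1, with a smaller good subgroup, applies to the contribution of each sector to $(1-t)Z_\tau^\nu(f)$. ∎

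## 6 Preliminary lemmas

Let $T$ be a complex torus and let $\operatorname{Log}:T\to X_*(T)\otimes\mathbb R$ be the logarithm of the absolute value. If $Y$ is a coset, $\operatorname{Log}Y$ is an affine subspace. For $p\in\operatorname{Log}Y$, the fiber $Y(p)\subset Y$ is a translate of a compact torus, and we give it the invariant probability measure. Let $R_Y$ be the ring of rational functions on $Y$ whose polar divisor is a union of cosets.

We fix a Euclidean structure on $X_*(T)\otimes\mathbb R$ and denote by $c_Y$ the point of $\operatorname{Log}Y$ closest to $0$. For each subtorus $T'$, we fix $\eta_{T'}\in\operatorname{Log}T'$ on which no nontrivial character of $T'$ vanishes. If $Y$ is a translate of $T'$ and $a\in R_Y$, we set
$$\int_{Y^+}a:=\int_{Y(c_Y+\epsilon\eta_{T'})}a\qquad(\epsilon>0\text{ small}).$$
The value does not depend on $\epsilon$. If $Y$ is a point, it is the value of $a$ there.

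An *arrangement* is a finite set of cosets of codimension one in $T$. Its *layers* are $T$ and the connected components of the intersections of its members. For a layer $Y$, let $Y^\circ$ be the complement in $Y$ of the smaller layers. The *walls* of $Y$ are the $\operatorname{Log}Y'$, for the layers $Y'\subset Y$ of codimension one. They cut $\operatorname{Log}Y$ into open *chambers*.

For such a pair $Y'\subset Y$, we choose a cocharacter $\iota$ such that $(y,\zeta)\mapsto y\,\iota(\zeta)$ is an isomorphism $Y'\times\mathbb C^*\to Y$. We take the same $\iota$ for parallel pairs. If $a$ is regular on $Y^\circ$, then
$$(\operatorname{Res}_{Y'}a)(y):=\operatorname{Res}_{\zeta=1}\,a(y\,\iota(\zeta))\frac{d\zeta}{\zeta}$$
is regular on $Y'^\circ$. A *flag* $\mathfrak f$ is a chain of layers $T=Y_0\supset\dots\supset Y_k=:Y_{\mathfrak f}$, with $k\geq0$, each of codimension one in the preceding one. We write $\operatorname{Res}_{\mathfrak f}$ for the composite of the successive residues.

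Suppose given a point $p_0$ in a chamber of $T$ and, for each layer $Y$, a point $o_Y$ in a chamber of $Y$. For a flag $\mathfrak f$, let $p_{j+1}$ be the point where the segment from $p_j$ to $o_{Y_j}$ meets $\operatorname{Log}Y_{j+1}$. If one of these points does not exist, we put $m_{\mathfrak f}=0$. Otherwise $m_{\mathfrak f}$ is the product of one sign for each crossing: $+1$ if $|\zeta|$ decreases and $-1$ if it increases.

We may move the $o_Y$ slightly inside their chambers, in order of decreasing dimension, so that no point of these finitely many segments lies on two distinct walls. We always assume this has been done. Then $p_{j+1}$ lies in a chamber of $Y_{j+1}$.

**6.1 Lemma.** *If $a$ is regular on $T^\circ$, then*
$$\int_{T(p_0)}a=\sum_{\mathfrak f}m_{\mathfrak f}\int_{Y_{\mathfrak f}(o_{Y_{\mathfrak f}})}\operatorname{Res}_{\mathfrak f}a.$$

*Proof.* The integral over $Y(p)$ of a function regular on $Y^\circ$ depends only on the chamber of $p$. Suppose that $p$ crosses a single wall at $p'$. The layers $Y'$ with this wall are parallel, so they have the same $\iota$. By Cauchy's theorem in $\zeta$, the integral on the side where $|\zeta|$ is larger exceeds the other by the sum of the integrals of the residues over the $Y'(p')$. We move $p_0$ to $o_T$, treat each residue in the same way, and conclude by induction on the dimension. ∎

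We now take $T=\mathbb C^*\times X$, where $X$ is a torus, with coordinates $(t,\chi)$. Let $Q$ be a product of factors $1-t^kb(\chi)$, with $k\ge0$ and $b$ a monomial. We assume that the factors with $k=0$ do not vanish on the maximal compact subgroup $X_u$. We make the following choices.

**(6.1)** The arrangement consists of the components of $\{Q=0\}$, and $p_0=(-C,0)$ with $C$ large. If $t$ is constant on $Y$, then $o_Y$ lies in the chamber used to define $\int_{Y^+}$. Otherwise $o_Y$ lies in a chamber over which $|t|$ is unbounded.

For $c\in\mathbb C^*$, let $\mathcal F(c)$ be the set of flags with $Y_{\mathfrak f}\subset\{t=c\}$.

**6.2 Lemma.** *Let $a\in Q^{-m}\mathbb C[X][t]$ for some $m$, and let $a_n$ be the coefficient of $t^n$ in $\int_{X_u}a(t,\chi)d\chi$. For large $n$,*
$$a_n=\sum_c\sum_{\mathfrak f\in\mathcal F(c)}m_{\mathfrak f}\int_{Y_{\mathfrak f}^+}\operatorname{Res}_{\mathfrak f}(t^{-n}a).$$
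*Each term with $\mathfrak f\in\mathcal F(c)$ is $c^{-n}$ times a polynomial in $n$.*

*Proof.* We have $a_n=\int_{T(p_0)}t^{-n}a$, and we apply Lemma 6.1. By Leibniz' rule, $\operatorname{Res}_{\mathfrak f}(t^{-n}a)$ is a finite sum $t^{-n}\sum_jn^ja_{\mathfrak f,j}$, where the $a_{\mathfrak f,j}$ are regular on $Y_{\mathfrak f}^\circ$ and independent of $n$. This gives the last assertion.

Suppose that $t$ is not constant on $Y=Y_{\mathfrak f}$. The chamber of $o_Y$ contains a ray $o_Y+\mathbb R_{\ge0}\eta$ along which $\log|t|$ increases at unit speed. The denominators of the $a_{\mathfrak f,j}$ are products of factors $1-b$, with $b$ a monomial. Since $\log|b|$ is affine and has no zero on the ray, these factors are bounded away from zero above the ray. So $|a_{\mathfrak f,j}|\le C'\exp(C'u)$ on $Y(o_Y+u\eta)$ for some constant $C'$. The integral does not depend on $u$. For $n>C'$ it tends to $0$ as $u\to+\infty$, hence it vanishes. ∎

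We return to an arbitrary torus $T$. A linear form on $\mathbb C[T]$ is called *toric* if it is a finite sum of forms
$$\varphi\longmapsto\int_{Y(p)}a\,\partial\varphi,\tag{6.2}$$
where $Y$ is a coset, $a\in R_Y$ has no pole on $Y(p)$, and $\partial$ is an invariant differential operator on $T$.

Let $\mathfrak n_Y$ be the complexified orthogonal complement of the direction of $\operatorname{Log}Y$. We view $\mathcal D_Y:=R_Y\otimes\operatorname{Sym}(\mathfrak n_Y)$ as a space of differential operators $\mathbb C[T]\to R_Y$ normal to $Y$. By Leibniz' rule it is a $\mathbb C[T]$-module for $(\varphi\cdot\Theta)(\varphi'):=\Theta(\varphi\varphi')$.

**6.3 Lemma.** *Every toric linear form can be written*
$$\varphi\longmapsto\sum_Y\int_{Y^+}\Theta_Y(\varphi)$$
*for a unique family of operators $\Theta_Y\in\mathcal D_Y$, almost all zero.*

*Proof.* For existence, we apply Lemma 6.1 to (6.2), on $Y$ with the arrangement of the poles of $a$. For each layer $Y'$ we take $o_{Y'}$ in the chamber defining $\int_{Y'^+}$. By Leibniz' rule we obtain a finite sum of forms $\int_{Y'^+}a'\partial'\varphi$. We write $\partial'$ as a sum of products of a tangential and a normal operator, and remove the tangential one by integration by parts.

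For uniqueness, suppose that a nonzero family represents $0$. Its product by any element of $\mathbb C[T]$ also represents $0$. Let $Y$ be maximal among the cosets with $\Theta_Y\ne0$. We multiply by a function which vanishes to high order on the other cosets occurring, but not identically on $Y$. This kills the other operators and multiplies the principal symbol of $\Theta_Y$ by a nonzero function. So we may assume that $Y$ alone occurs.

If $b$ is a monomial equal to $1$ on $Y$, multiplication by $b-1$ lowers the order and differentiates the principal symbol along $db$. These differentials span $\mathfrak n_Y^*$. We may therefore reduce to the case where $\Theta_Y$ is multiplication by a nonzero $a\in R_Y$. Then all Fourier coefficients of $a$ vanish on the contour. Hence $a$ vanishes on this Zariski dense subset of $Y$, a contradiction. ∎

## 7 Spectral side of the local relative trace formula

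For each $\tau$, let $Q_\tau$ be the product of the denominator of $\mu_\tau$ and of the factors $1-t^Nb_1b_2$, $b_i\in\mathcal B_i(\tau)$. We make the choices (6.1) on $\mathbb C^*\times X(M)$. They give finite sets of flags $\mathcal F_\tau(c)$ and numbers $m_{\mathfrak f}$, none of which depend on $f$.

**7.1 Theorem.** *For all $f_1,f_2\in C_c^\infty(G)$ and all large $n$,*
$$K^n(f)=\sum_\tau\sum_c\sum_{\mathfrak f\in\mathcal F_\tau(c)}m_{\mathfrak f}\int_{Y_{\mathfrak f}^+}\operatorname{Res}_{\mathfrak f}\big(t^{-n}\mu_\tau Z_\tau(f)\big).$$
*The sums are finite. The terms with $c=1$ add up to $\mathcal J^n(f)$, for every $n\in\mathbb Z$.*

*Proof.* By Lemma 4.1, $K^n(f)$ is the coefficient of $t^n$ in $\sum_\tau\int_{X(M)_u}\mu_\tau Z_\tau(f)\,d\chi$. By Proposition 5.1, Lemma 6.2 applies to each term. ∎

The flag $\mathbb C^*\times X(M)\supset\{1\}\times X(M)$ has $m_{\mathfrak f}=-1$. By (2.1), its term is the integral of $\mu_\tau$ times the polynomial part of $K_\chi^n(f)$, computed for generic $\chi$. The other flags give residual terms. These two kinds of terms play the roles of the contour integrals and of the derivatives at $z=1$ in ([DH] Theorem 7.3).

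To obtain invariant terms, we regroup according to cuspidal support. We call a distribution $D$ on $G$ *toric* if, for all $\mathfrak s$ and all $f\in C_c^\infty(G)$, the linear form $\varphi\mapsto D(\varphi^\natural f)$ on $\mathbb C[T_{\mathfrak s}]$ is toric.

**7.2 Proposition.** *The distributions $f_1\mapsto\mathcal J_k(f_1\otimes f_2)$ are toric. Every definable Radon measure on $G$ is toric.*

*Proof.* By (3.2), replacing $f_1$ by $\varphi^\natural f_1$ kills $Z_\tau(f)$ if the $\pi_\chi$ do not belong to $\mathfrak s$. Otherwise it multiplies $Z_\tau(f)$ by the average of the $\varphi\circ w\circ j_\tau$, $w\in W_{\mathfrak s}$. By Theorem 7.1 and Leibniz' rule, $\mathcal J_k(\varphi^\natural f_1\otimes f_2)$ is a finite sum of terms
$$\int_{Y(p)}a\,\partial(\varphi\circ w\circ j_\tau),$$
where $Y\subset X(M)$, $p$, $a$ and $\partial$ are independent of $\varphi$. The map $w\circ j_\tau$ is a translate of an injective homomorphism. It therefore carries this term to one of the form (6.2) on $T_{\mathfrak s}$.

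Let $\nu$ be a definable Radon measure. By (3.1), $\int_{|g|\le n}f\,d\nu$ is the coefficient of $t^n$ in $\sum_\tau\int_{X(M)_u}\mu_\tau Z_\tau^\nu(f)\,d\chi$. It equals $\nu(f)$ for large $n$. We take polynomial parts at $n=0$, using Proposition 5.2 and Lemma 6.2, and obtain
$$\nu(f)=\sum_\tau\sum_{\mathfrak f\in\mathcal F(1)}m_{\mathfrak f}\int_{Y_{\mathfrak f}^+}\operatorname{Res}_{\mathfrak f}\big(\mu_\tau Z_\tau^\nu(f)\big).\tag{7.1}$$
Here the flags are those of the denominator of $\mu_\tau Z_\tau^\nu(f)$. The same denominator serves for all the functions $\varphi^\natural f$, and we conclude as before. ∎

Let $\pi$ be a representation of finite length. Let $\xi_1$ be an $H_1$-invariant linear form on $\pi$, and $\xi_2$ an $H_2$-invariant linear form on its contragredient. The distribution $f\mapsto\langle\xi_1,\pi(f)\xi_2\rangle$ is called a *relative character* of $\pi$. We consider the following condition.

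**(FT)** For $i=1,2$ and every compact open subgroup $J$, the space $C_c^\infty(G/H_i)^J$ is finitely generated over the Hecke algebra of $J$.

It holds for symmetric subgroups ([AGS] §1.5.1).

**7.3 Proposition.** *Let $D$ be a toric distribution. For each $\mathfrak s$ and each coset $Y\subset T_{\mathfrak s}$, there is a linear map $f\mapsto(\lambda\mapsto D_{Y,\lambda}(f))$ from $C_c^\infty(G)$ to $R_Y$ with the following properties.*

1. *For each $f$, almost all these functions vanish, and*
$$D(f)=\sum_{\mathfrak s}\sum_Y\int_{Y^+}D_{Y,\lambda}(f)\,d\lambda.$$
2. *If $D$ is an eigenvector of an element of $G\times G$, each of these maps is one too, with the same eigenvalue.*
3. *For each $f$ there is $k$ such that $D_{Y,\lambda}(\mathfrak m_\lambda^kf)=0$ for $\lambda$ outside finitely many proper cosets of $Y$.*

*Assume moreover that $D$ is $L$-invariant and that (FT) holds. Then:*

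4. *For each $\mathfrak s$, only finitely many $Y$ occur. The integer $k$ and the excluded cosets can be chosen independently of $f$. Outside these cosets, $D_{Y,\lambda}$ is a relative character of a representation whose irreducible subquotients have cuspidal support $(M_{\mathfrak s},\sigma\otimes\lambda)$.*
5. *Each $Y$ which occurs lies in the Zariski closure $\Sigma_{\mathfrak s}\subset T_{\mathfrak s}$ of the cuspidal supports of the representations in the support of $L^2(G/H_2)$.*

*Proof.* By Lemma 6.3, there are unique operators $\Theta_Y(f)\in\mathcal D_Y$ such that
$$D(\varphi^\natural f)=\sum_Y\int_{Y^+}\Theta_Y(f)(\varphi).$$
We put $D_{Y,\lambda}(f):=\Theta_Y(f)(1)(\lambda)$. Taking $\varphi=1$ and summing over $\mathfrak s$ gives 1. Uniqueness shows that $\Theta_Y(f)$ is linear in $f$ and in $D$. It also gives 2, because $\varphi^\natural$ commutes with $G\times G$. Since $(z\varphi)^\natural=z\varphi^\natural$, it gives
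$$\Theta_Y(zf)=z\cdot\Theta_Y(f),\qquad z\in\mathfrak Z_{\mathfrak s}.\tag{7.2}$$
Thus $D_{Y,\lambda}(zf)=\Theta_Y(f)(z)(\lambda)$. This proves 3, with $k$ larger than the order of $\Theta_Y(f)$ and $\lambda$ outside the poles of its coefficients.

Under the additional hypotheses, $\Theta_Y$ factors through the space $C_{\mathfrak s}$ of $L$-coinvariants of $1_{\mathfrak s}C_c^\infty(G)$. For $J$ small enough, every representation in $\mathfrak s$ is generated by its $J$-fixed vectors. Convolution then gives a surjection
$$1_{\mathfrak s}C_c(H_1\backslash G/J)\otimes_{\mathfrak Z_{\mathfrak s}}1_{\mathfrak s}C_c(J\backslash G/H_2)\longrightarrow C_{\mathfrak s}.$$
The $\mathfrak s$-part of the Hecke algebra is finite over $\mathfrak Z_{\mathfrak s}$ [BD]. So (FT) implies that $C_{\mathfrak s}$ is a finitely generated $\mathfrak Z_{\mathfrak s}$-module. Applying (7.2) to a finite set of generators gives the uniformity in 4.

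The representation
$$\pi:=1_{\mathfrak s}C_c^\infty(G/H_2)/\mathfrak m_\lambda^kC_c^\infty(G/H_2)$$
is generated by its $J$-fixed vectors, which form a finite dimensional space. So it has finite length, and its subquotients have the stated cuspidal support. The natural map $C_c^\infty(G)\to\pi$ has the form $f\mapsto\pi(f)\xi_2$. The distribution $D_{Y,\lambda}$ factors through it by an $H_1$-invariant form $\xi_1$. This proves 4.

Let $z\in\mathfrak Z_{\mathfrak s}$ vanish on $\Sigma_{\mathfrak s}$. Then $z$ acts by zero on $C_c^\infty(G/H_2)\subset L^2(G/H_2)$, hence on $C_{\mathfrak s}$. By (7.2), $z\cdot\Theta_Y(f)=0$. If $\Theta_Y(f)\ne0$, its principal symbol shows that $z$ vanishes on $Y$. The closed set $\Sigma_{\mathfrak s}$ is $W_{\mathfrak s}$-stable, so it is cut out by such $z$. This proves 5. ∎

## 8 A local relative trace formula for $(G,H_1,H_2)$

Let $\phi:G\to G/\!\!/L$ be the categorical quotient. By Luna's theorem [L1], generic double cosets of two reductive subgroups are closed. By the existence of a principal stratum [L2], there is then a nonzero $L$-invariant regular function $\Delta$ on $G$, defined over $F$, with the following properties. On $\{\Delta\ne0\}$, the map $\phi$ is smooth, its geometric fibers are single orbits, and the stabilizers are reductive and geometrically conjugate. We put $G^{\rm reg}:=\{g\in G:\Delta(g)\ne0\}$.

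Let $\gamma\in G^{\rm reg}$, with stabilizer $L_\gamma$. Since $L_\gamma$ is reductive, its fixed variety is smooth and $\phi$ is submersive on it at $\gamma$. So $\phi$ has an analytic section through $\gamma$ with values in this variety, defined on a compact open set $U$. The stabilizers along the section contain $L_\gamma$ and are geometrically conjugate to it, hence equal to it.

The action thus identifies $\phi^{-1}(U)$ with the product of $U$ and the $F$-points of the algebraic orbit of $\gamma$. The orbits of $L$ in these $F$-points are open and closed. We obtain:

**(8.1)** The point $\gamma$ has an $L$-stable open and closed neighborhood in $G$ which is equivariantly isomorphic to $L/L_\gamma\times U$.

We choose Haar measures on the stabilizers, compatible with conjugation, and put $O_\gamma(f_1):=\int_{L/L_\gamma}f_1(l\cdot\gamma)\,dl$. By (8.1), this function of $\gamma$ is locally constant, and there is a measure $d\gamma$ on $L\backslash G^{\rm reg}$ such that $\int_Gf_1=\int O_\gamma(f_1)d\gamma$. We set
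$$w^n_\gamma(l_1,l_2):=\operatorname{vol}\{s\in L_\gamma:|l_2sl_1^{-1}|\le n\}.$$
The substitutions $g=l_2\cdot\gamma$ and $l=l_2sl_1^{-1}$ give
$$K^n(f)=\int_{L\backslash G^{\rm reg}}\iint_{(L/L_\gamma)^2}f_1(l_1\cdot\gamma)f_2(l_2\cdot\gamma)\,w^n_\gamma(l_1,l_2)\,dl_1\,dl_2\,d\gamma.\tag{8.2}$$
Let $d_\gamma$ be the split rank of the center of the identity component of $L_\gamma$.

**8.1 Lemma.** *For large $n$, the sequence $w_\gamma^n(l_1,l_2)$ is an exponential polynomial. Its polynomial part $v_\gamma^n(l_1,l_2)$ has degree exactly $d_\gamma$, and its leading coefficient $\kappa(\gamma)$ does not depend on $l_1,l_2$. If $d_\gamma=0$, then $\kappa(\gamma)^{-1}ds$ is the Euler–Poincaré measure of $L_\gamma$.*

*Proof.* Let $S$ be the identity component of $L_\gamma$. Each coset of $S$ contributes a volume of the same kind for $S$, with $l_2$ modified. So we study $\alpha(s):=|l_2sl_1^{-1}|$ on $S$.

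Let $A$ be the maximal central split torus of $S$ and let $\Gamma:=\varpi^{X_*(A)}$. Let $I$ be the Iwahori subgroup of a chamber in the apartment of $A_S$, and let $\ell(s)$ be the length of $IsI$ in the Iwahori–Weyl group. The function $\ell$ is definable. Indeed $\varpi^{X_*(A_S)}$ has finite index in that group, and $\ell(w\varpi^e)$ counts separating walls, so it is a Presburger function of $e$.

By Lemma 2.1, the series $Z(t,u):=\int_St^{\alpha(s)}u^{\ell(s)}ds$ is a finite sum of terms
$$c\,t^{n_0}u^{m_0}\prod_j\big(1-q^{\rho_S(e_j)}t^{\|e_j\|}u^{\ell(\varpi^{e_j})}\big)^{-1}.$$
Setting $u=1$ gives the first assertion. The integers $\rho_S(e_j)$ and $\ell(\varpi^{e_j})$ vanish if $e_j$ is central and are positive otherwise. At most $d_\gamma$ of the $e_j$ are central. Hence $Z_1:=(1-t)^{d_\gamma}Z$ is regular at $(1,1)$, and at $(1,u)$ for small $u$.

Let $b>0$ be the volume of the unit ball of $\|\cdot\|$ in $X_*(A)\otimes\mathbb R$, the lattice having covolume one. By (4.1), the number of $g\in\Gamma$ with $\alpha(sg)\le n$ is equivalent to $bn^{d_\gamma}$. By (2.5), the quotient of two such $g$ has size $O(n+1)$, uniformly in $s$. So this number is $O((n+1)^{d_\gamma})$, uniformly in $s$.

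Let $S^\flat$ be the subgroup generated by the parahoric subgroups, with affine Weyl group $W_{\rm aff}$. For small $u>0$, dominated convergence as $t$ increases to $1$ gives
$$Z_1(1,u)=d_\gamma!\,b\int_{S/\Gamma}u^{\ell(s)}ds=d_\gamma!\,b\,[S:S^\flat\Gamma]\operatorname{vol}(I)\,W(u),$$
where $W(u):=\sum_{w\in W_{\rm aff}}[IwI:I]\,u^{\ell(w)}$. Both sides are rational in $u$, so $W$ is regular at $1$ and the identity holds there. By (2.2), the coefficient of $n^{d_\gamma}$ in $v_\gamma^n$ is
$$\kappa(\gamma)=b\,[L_\gamma:S^\flat\Gamma]\operatorname{vol}(I)\,W(1).$$

By ([Se] Proposition 26), $1/W$ is an alternating sum of the inverses of the Poincaré polynomials of the finite standard parabolic subgroups of $W_{\rm aff}$, taken at the inverse parameters. It is therefore finite at $u=1$, and $\kappa(\gamma)\neq0$. Finally, the Euler–Poincaré measure of $S^\flat$ gives $I$ the mass $W(1)^{-1}$ ([Se] Théorème 6). Passing to an overgroup of finite index divides this measure by the index. This proves the last assertion. ∎

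We define the weighted orbital integral by
$$WO^n_\gamma(f):=\iint_{(L/L_\gamma)^2}f_1(l_1\cdot\gamma)f_2(l_2\cdot\gamma)\,v^n_\gamma(l_1,l_2)\,dl_1\,dl_2.$$

Suppose first that $f_2$ is supported in $G^{\rm reg}$. Its support is covered by finitely many sets (8.1). In each of them, $l_1$ and $l_2$ stay in a compact subset of $L/L_\gamma$. Moreover $w_\gamma^n$ depends only on the double cosets $K_Ll_iL_\gamma$. So (8.2) is a finite linear combination of weights, with coefficients independent of $n$, and
$$\mathcal J^n(f)=\int_{L\backslash G^{\rm reg}}WO_\gamma^n(f)\,d\gamma.\tag{8.3}$$

For general $f$ this integral may diverge. For $m\in\mathbb N$, let $f^{(m)}$ be obtained by multiplying $f_2$ by the characteristic function of $\{\operatorname{val}\Delta\le m\}$. The numbers $K^n(f^{(m)})$ are linear combinations of volumes of definable families indexed by $(n,m)$. By (2.7), the series
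$$\Phi_f(t,u):=\sum_{n,m\ge0}K^n(f^{(m)})\,t^nu^m$$
is rational, with denominator a product of factors $1-ct^au^b$, where $(a,b)\in\mathbb N^2\setminus\{0\}$. For such a function, the residue at $1$ in one variable may be computed term by term in the expansion in the other variable.

By (2.1) and (8.3), the integral of $WO^n_\gamma(f)$ over $\{\operatorname{val}\Delta\le m\}$ therefore has a rational generating series in $m$. We define the *finite part* $\operatorname{pf}\int WO_\gamma^n(f)d\gamma$ as the value at $m=0$ of its polynomial part. It is the ordinary integral when the latter converges. We also set
$$\mathcal J^n_{\rm sing}(f):=\big(\operatorname{Res}_{t=1}\operatorname{Res}_{u=1}-\operatorname{Res}_{u=1}\operatorname{Res}_{t=1}\big)\frac{t^{-n}\Phi_f(t,u)}{tu},\tag{8.4}$$
where each residue is that of a function of one variable. This vanishes unless $\Phi_f$ has a polar curve through $(1,1)$ other than $t=1$ and $u=1$.

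**8.2 Theorem.** *Let $H_1,H_2$ be connected reductive subgroups of $G$ and let $f_1,f_2\in C_c^\infty(G)$.*

1. *(Local relative trace formula.) For every $n\in\mathbb Z$,*
$$\operatorname{pf}\!\int_{L\backslash G^{\rm reg}}WO^n_\gamma(f)\,d\gamma+\mathcal J^n_{\rm sing}(f)=\sum_\tau\sum_{\mathfrak f\in\mathcal F_\tau(1)}m_{\mathfrak f}\int_{Y_{\mathfrak f}^+}\operatorname{Res}_{\mathfrak f}\big(t^{-n}\mu_\tau Z_\tau(f)\big).$$
*If $f_1$ or $f_2$ is supported in $G^{\rm reg}$, the integral on the left converges and $\mathcal J^n_{\rm sing}(f)=0$.*

2. *(Invariant part.) Assume (FT). Then*
$$\mathcal J_d(f)=\sum_{\mathfrak s}\sum_Y\int_{Y^+}B_{Y,\lambda}(f_1,f_2)\,d\lambda.$$
*For each $\mathfrak s$, the cosets $Y\subset T_{\mathfrak s}$ form a finite set independent of $f$. The bilinear form $B_{Y,\lambda}$ is rational in $\lambda$. Outside a fixed finite union of proper cosets of $Y$, it is a finite sum of products of a relative character at $f_1$ and a relative character at $f_2$. If $f_1$ or $f_2$ is supported in $G^{\rm reg}$, then*
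$$\mathcal J_d(f)=\int_{d_\gamma=d}\kappa(\gamma)\,O_\gamma(f_1)\,O_\gamma(f_2)\,d\gamma.$$
*When $d=0$, this integral is over all regular orbits and $\mathcal J_d(f)$ is the common value of the two sides in 1.*

*Proof.* By (2.1), the finite part is $\operatorname{Res}_{u=1}\operatorname{Res}_{t=1}$ of $t^{-n}\Phi_f/(tu)$. For fixed $n$, the sequence $K^n(f^{(m)})$ converges to $K^n(f)$, because $\{\Delta=0\}$ has measure zero. Hence
$$\sum_nK^n(f)t^n=-\operatorname{Res}_{u=1}\frac{\Phi_f(t,u)}{u}.$$
So $\mathcal J^n(f)$ is the iterated residue in the other order. The left side in 1 is thus $\mathcal J^n(f)$, and so is the right side by Theorem 7.1. If $f_1$ or $f_2$ has regular support, the invariance of $\Delta$ shows that $f$ and $f^{(m)}$ have the same kernel and the same weighted orbital integrals for large $m$. Then (8.3) holds for $f$. This completes the proof of 1.

Take $f_1=f_2\ge0$ nonzero and supported in a set (8.1). Lemma 8.1 shows that (8.3) has degree $d_\gamma$. So $d_\gamma\le d$ for all regular $\gamma$, by Proposition 4.2. The geometric formula for $\mathcal J_d$ is now the coefficient of $n^d$ in (8.3).

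We apply Proposition 7.3 to $D=\mathcal J_d(\cdot\otimes f_2)$. We write $\Theta_Y(f_1,f_2)$ for its operators and put $B_{Y,\lambda}(f_1,f_2):=D_{Y,\lambda}(f_1)$. By uniqueness and Proposition 4.2, $\Theta_Y$ is bilinear and $L$-invariant in each variable.

Let $z\mapsto\check z$ be the involution of the Bernstein center defined by $(zf_1)^\vee=\check z\check f_1$, and let $\check{\mathfrak s}$ be the contragredient component. Lemma 4.1 gives $K^n(zf_1\otimes f_2)=K^n(f_1\otimes\check zf_2)$. Hence
$$\Theta_Y(zf_1,f_2)=\Theta_Y(f_1,\check zf_2)=z\cdot\Theta_Y(f_1,f_2).$$
The modules $C_{\mathfrak s}$ and $C_{\check{\mathfrak s}}$ are finitely generated, so the cosets, orders and poles are uniform in $f$. The form $B_{Y,\lambda}$ factors through
$$C_{\mathfrak s}/\mathfrak m_\lambda^kC_{\mathfrak s}\ \times\ C_{\check{\mathfrak s}}/\check{\mathfrak m}_\lambda^kC_{\check{\mathfrak s}}.$$
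Both spaces have finite dimension. Their linear forms are relative characters, by the proof of Proposition 7.3. ∎

## 9 Inversion of orbital integrals

**9.1 Theorem.** *Let $L'$ be any algebraic subgroup of $G\times G$. Let $\nu$ be an $L'$-invariant measure on an orbit of $L'$ in $G$ which is finite on compact subsets of $G$. Then*
$$\nu(f)=\sum_{\mathfrak s}\sum_{Y\subset T_{\mathfrak s}}\int_{Y^+}\nu_{Y,\lambda}(f)\,d\lambda,\qquad f\in C_c^\infty(G),$$
*where the sum is finite for each $f$. The functions $\lambda\mapsto\nu_{Y,\lambda}(f)$ lie in $R_Y$, are unchanged when $f$ is translated by $L'$, and satisfy assertion 3 of Proposition 7.3.*

*Suppose $L'=H_1\times H_2$, with $H_1,H_2$ symmetric or more generally satisfying (FT). Then finitely many $Y$ occur for each $\mathfrak s$, and they lie in $\Sigma_{\mathfrak s}$. Outside finitely many proper cosets of $Y$, the distribution $\nu_{Y,\lambda}$ is a relative character of a representation of finite length with cuspidal support $(M_{\mathfrak s},\sigma\otimes\lambda)$.*

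*Proof.* The orbit $L'\cdot\gamma$ is a definable submanifold. Let $\omega$ be a nonzero form of top degree on its tangent space at $\gamma$. Up to a constant, the density of $\nu$ takes the value $|\omega(l^{-1}\mathbf v)|_F$ on a tangent frame $\mathbf v$ at $l\cdot\gamma$. So $\nu$ is a definable Radon measure, and Propositions 7.2 and 7.3 apply. ∎

The densities $\nu_{Y,\lambda}$ are obtained from (7.1) by the finitely many contour shifts of Lemma 6.3. The orbit need not be regular or closed. We may also twist $\nu$ by a character of $L'$ of finite order, trivial on the stabilizer and with definable kernel, such as a quadratic character of a determinant. The twisted measure is a linear combination of definable measures, so assertions 1 to 3 of Proposition 7.3 hold for it.

At regular points, the trace formula gives more precise information. The following result extends ([DH] Corollary 8.2). When $H_1=H_2$ is symmetric, we take $\Delta$ divisible by the discriminant of the symmetric space. Relative characters are then locally constant functions on $G^{\rm reg}$ ([RR] §5; [AGS] §1.3).

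**9.2 Corollary.** *Let $\gamma\in G^{\rm reg}$ and $f_1\in C_c^\infty(G)$.*

1. *If $f_2$ has integral $1$ and is supported close enough to $\gamma$, then $\kappa(\gamma)O_\gamma(f_1)$ is the coefficient of $n^{d_\gamma}$ in the spectral side of Theorem 8.2.*
2. *Suppose that $H_1=H_2$ is symmetric and $d_\gamma=d$. Let $B_{Y,\lambda}(f_1,\gamma)$ be the value at $\gamma$ of the relative character $B_{Y,\lambda}(f_1,\cdot)$. It is rational in $\lambda$, and*
$$O_\gamma(f_1)=\frac1{\kappa(\gamma)}\sum_{\mathfrak s}\sum_Y\int_{Y^+}B_{Y,\lambda}(f_1,\gamma)\,d\lambda.$$

*Proof.* If $f_2$ is supported in a set (8.1), then (8.3) and Lemma 8.1 give
$$\mathcal J_{d_\gamma}(f)=\kappa(\gamma)\int_Gf_2(g)\,O_g(f_1)\,dg.$$
The local constancy of $O_g(f_1)$ proves 1.

For 2, fix $Y$ and a countable basis $(U_j)$ of compact open neighborhoods of $\gamma$. The distribution $B_{Y,\lambda}(f_1,\cdot)$ is constant on $U_j$ exactly when it kills the functions of integral zero supported in $U_j$. This is a Zariski closed condition on $\lambda$ outside the excluded cosets, and each such $\lambda$ satisfies it for some $j$. An irreducible complex variety is not a countable union of proper closed subsets, so one $j$ serves for all $\lambda$. Only finitely many $Y$ occur for the given $f_1$. We can therefore take $f_2$ supported in all the corresponding $U_j$, and apply 1 together with Theorem 8.2. ∎

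**Remark.** The Zariski closure $\Sigma_{\mathfrak s}$ cannot be replaced by the spectrum of $L^2(G/H_2)$ itself. Let $q$ be odd, let $(V,Q)$ be a split quadratic space of dimension $2m\ge6$, and let $\Lambda$ be a self-dual lattice. Let $G=SO(V)$ and $X=\{Q=1\}=G/H$, where $H$ fixes $x_0\in X\cap\Lambda$. Let $\nu$ be the invariant measure on the closed $H$-orbit $X\cap x_0^\perp$. For $j\geq0$, let $X_j$ be the set of $x\in X$ such that $\varpi^jx$ is primitive in $\Lambda$. By scaling, $\operatorname{vol}(X_j)\asymp q^{(2m-2)j}$ and $\nu(X_j)\asymp q^{(2m-3)j}$.

Let $\mathcal H$ be the self-adjoint Hecke operator which sums over the neighbors of $\Lambda$. These are indexed by the isotropic lines of $\Lambda/\varpi\Lambda$. Sorting the lines by their position relative to the reduction of $\varpi^jx$, we find that $\mathcal H$ acts on functions of $j$ by
$$\mathcal Hh(j)=q^{2m-2}h(j+1)+b\,h(j)+h(j-1)\qquad(j\ge1),$$
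$$\mathcal Hh(0)=(q^{2m-2}+q^{m-1})h(1)+(b+1-q^{m-1})h(0),$$
where $q^{2m-2}+b+1$ is the number of isotropic lines. Put $\lambda_0:=b+2q^{m-1}$ and $\lambda_1:=b+q^{2m-3}+q$, so that $\lambda_1>\lambda_0$.

The function $h_0(j)=q^{-(m-1)j}$ satisfies $\mathcal Hh_0\le\lambda_0h_0$. By Schur's test, $\mathcal H$ has norm at most $\lambda_0$ on $L^2(X)$. The function $h_1(j)=q^{-j}-q^{-(2m-3)j}\geq0$ satisfies $\mathcal Hh_1\ge\lambda_1h_1$, and it is bounded by a multiple of $\nu(X_j)/\operatorname{vol}(X_j)$. Hence $\nu(\mathcal H^k\mathbf 1_{X_1})\ge c\lambda_1^k$ for some $c>0$. An absolutely convergent integral of eigendistributions over the spectrum of $L^2(X)$ would give $O(\lambda_0^k)$. So the inversion of $\nu$ requires terms outside that spectrum.

## References

[AGS] A. Aizenbud, D. Gourevitch, E. Sayag, *$\mathfrak z$-finite distributions on $p$-adic groups*, Adv. Math. 285 (2015); arXiv:1405.2540.

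[Ar1] J. Arthur, *A local trace formula*, Publ. Math. IHÉS 73 (1991).

[Ar2] J. Arthur, *On the Fourier transforms of weighted orbital integrals*, J. reine angew. Math. 452 (1994).

[Ar3] J. Arthur, *A Paley–Wiener theorem for real reductive groups*, Acta Math. 150 (1983).

[BK] Y. Benoist, T. Kobayashi, *Tempered reductive homogeneous spaces*, J. Eur. Math. Soc. 17 (2015).

[BD] J. Bernstein, *Le « centre » de Bernstein* (rédigé par P. Deligne), in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

[BP] R. Beuzart-Plessis, *Comparison of local relative characters and the Ichino–Ikeda conjecture for unitary groups*, J. Inst. Math. Jussieu 20 (2021).

[CGH] R. Cluckers, J. Gordon, I. Halupczok, *Integrability of oscillatory functions on local fields: transfer principles*, Duke Math. J. 163 (2014); arXiv:1111.4405.

[DH] P. Delorme, P. Harinck, *A local relative trace formula for $PGL(2)$*, arXiv:1608.08475.

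[DHSo] P. Delorme, P. Harinck, S. Souaifi, *Geometric side of a local relative trace formula*, arXiv:1506.09112.

[D] J. Denef, *On the evaluation of certain $p$-adic integrals*, Séminaire de théorie des nombres, Paris 1983–84, Progr. Math. 59 (1985).

[F] B. Feigon, *A relative trace formula for $PGL(2)$ in the local setting*, Pacific J. Math. 260 (2012).

[JLR] H. Jacquet, E. Lapid, J. Rogawski, *Periods of automorphic forms*, J. Amer. Math. Soc. 12 (1999).

[K] F. Kassel, *Proper actions on corank-one reductive homogeneous spaces*, J. Lie Theory 18 (2008).

[L1] D. Luna, *Sur les orbites fermées des groupes algébriques réductifs*, Invent. Math. 16 (1972).

[L2] D. Luna, *Slices étales*, Mém. Soc. Math. France 33 (1973).

[M] I. G. Macdonald, *Spherical functions on a group of $p$-adic type*, Ramanujan Institute, 1971.

[O] E. Opdam, *On the spectral decomposition of affine Hecke algebras*, J. Inst. Math. Jussieu 3 (2004).

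[RR] C. Rader, S. Rallis, *Spherical characters on $p$-adic symmetric spaces*, Amer. J. Math. 118 (1996).

[R] D. Renard, *Représentations des groupes réductifs $p$-adiques*, Cours Spécialisés 17, SMF, 2010.

[Sa] Y. Sakellaridis, *The Schwartz space of a smooth semi-algebraic stack*, Selecta Math. 22 (2016).

[Se] J.-P. Serre, *Cohomologie des groupes discrets*, Ann. of Math. Studies 70 (1971).

[W] J.-L. Waldspurger, *La formule de Plancherel pour les groupes $p$-adiques (d'après Harish-Chandra)*, J. Inst. Math. Jussieu 2 (2003).
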